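\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\title{Complete energy cascade and instability\\ for the irrotational Euler-Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Small, localized, irrotational perturbations of the constant equilibrium of the one-fluid Euler-Maxwell system are known to stay small for all time in dimensions three and two. We prove that, without localization, this equilibrium is unstable in dimensions two and one: smooth, compactly supported, irrotational data which are arbitrarily small in $H^N$ produce a density which is arbitrarily large in $H^s$, for any $N$ and any $s>0$. The solutions keep a small amplitude and send all but an arbitrarily small fraction of their energy to arbitrarily high frequencies. As a consequence, the data with a global bounded solution form a meager set. The proof combines a ladder of Raman resonances, a depletion theorem for the three-wave system, and energy estimates.
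\end{abstract}

\begin{quote}
\footnotesize\tableofcontents
\end{quote}

\section{Introduction}

\subsection{Stability of a plasma at rest}

In a neutral gas, arbitrarily small disturbances can become singular in finite time~\cite{Sid}. In a plasma, the electromagnetic field makes sound waves dispersive, and Guo~\cite{Guo} discovered that this can keep small irrotational flows smooth forever. Germain and Masmoudi~\cite{GM} established this for the one-fluid Euler-Maxwell system in dimension three, and Deng, Ionescu and Pausader~\cite{DIP} in dimension two.

These theorems ask for smallness in norms which measure localization around a point. The equations are translation invariant, and their conserved energy is comparable to an unweighted $L^2$ norm. The basic stability question is therefore whether an irrotational perturbation which is small in $H^N$ stays small. For Euler-Maxwell the issue is the resonance between light and sound: localization limits its effect, and one would like to know whether it can otherwise drive energy to small scales. We show that it can.

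\subsection{The equation}

With the normalization of~\cite{GM}, the density $\rho=1+n$, the velocity $u$ and the fields $E,B$ solve
\begin{equation*}
(EM)\qquad
\left\{
\begin{array}{l}
\partial_t \rho + \nabla\cdot(\rho u)=0\\
\partial_t u + u\cdot\nabla u + \rho^{-1}p'(\rho)\nabla\rho = -E-u\times B\\
\partial_t E-\nabla\times B=\rho u\\
\partial_t B+\nabla\times E=0 .
\end{array}
\right.
\end{equation*}
The pressure $p$ is any smooth function on $(0,\infty)$ with $p'>0$. We only assume that sound is slower than light:
$$
c\overset{def}{=}\sqrt{p'(1)}\in(0,1).
$$
A datum or a solution is called \emph{irrotational} if
\begin{equation}\label{constraints}
\nabla\cdot E=-n\qquad\mbox{and}\qquad B=\nabla\times u .
\end{equation}
Both relations are propagated, since $\partial_t(\nabla\cdot E+n)=0$ and $\Omega=B-\nabla\times u$ solves $\partial_t\Omega=\nabla\times(u\times\Omega)$. In dimension $d\in\{1,2,3\}$, the unknowns depend on $(x_1,\dots,x_d)$ only. We write
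$$
U=(cn,u,E,B).
$$
For solutions of small amplitude, the conserved energy is $\frac12\|U\|_2^2\,(1+O(\|U\|_\infty))$.

\subsection{The two families of waves near the equilibrium}

The irrotational linearized system carries longitudinal waves, which we call \emph{plasmons}, and transverse waves, which we call \emph{photons}. Their dispersion relations are respectively
$$
\Lambda_a(\xi)=\sqrt{1+c^2|\xi|^2}\qquad\mbox{and}\qquad\Lambda_b(\xi)=\sqrt{1+|\xi|^2}.
$$
Because $c<1$, the equation $\Lambda_b(k+l)=\Lambda_b(k)+\Lambda_a(l)$ has solutions. This is the Raman resonance, in which a photon absorbs or emits a plasmon. However large $k>0$ is, there is a solution $l>0$ of size $O(1)$. Plasmons of bounded frequency can thus carry a photon, one step at a time, to any frequency.

\subsection{Main results}

Our first theorem describes the cascade.

\begin{thm}\label{thmcascade}
Let $d\in\{1,2,3\}$ and $N\in\mathbb N$. There is $C_N$, depending only on $N$ and $c$, with the following property. Given $K\geq1$ and $\delta>0$, there exist $C,T,h_0>0$ such that for every $h\in(0,h_0)$, $(EM)$ has a smooth irrotational solution on $[0,T/h]\times\R^d$, supported in $\{|x|\leq C/h\}$, which satisfies
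\begin{equation}\label{size}
C^{-1}h^{\frac{3-d}4}\leq\|U(0)\|_2\leq Ch^{\frac{3-d}4},\qquad
\|U(0)\|_{H^N}\leq C_N\|U(0)\|_2,\qquad
\sup_t\|U(t)\|_{W^{N,\infty}}\leq Ch,
\end{equation}
and, at the final time,
\begin{gather}
\|P_{<K}U(T/h)\|_2^2\leq\delta\|U(0)\|_2^2,\qquad
\|P_{\geq K}U(T/h)\|_2^2\geq(1-\delta)\|U(0)\|_2^2,\label{transfer}\\
\|P_{\geq K}\,cn(T/h)\|_2^2\geq\Big(\frac c{1+c}-\delta\Big)\|U(0)\|_2^2.\label{density}
\end{gather}
\end{thm}

If $d\leq2$, these data tend to zero in $H^N$ as $h\to0$. This leads to the second theorem, in which $\mathcal X^N$ is the set of irrotational data in $H^N(\R^d)$ with $\inf\rho>0$. It is an open subset of a closed subspace of $H^N$.

\begin{thm}\label{thminstab}
Let $d\in\{1,2\}$ and let $N\geq3$ be an integer.

(i) For all $s,\epsilon,M>0$, there are $T>0$ and a smooth, compactly supported, irrotational solution of $(EM)$ on $[0,T]\times\R^d$ such that
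$$
\|U(0)\|_{H^N}\leq\epsilon,\qquad\sup_{[0,T]}\|U(t)\|_{W^{N,\infty}}\leq\epsilon,\qquad\|n(T)\|_{H^s}>M .
$$

(ii) For all data outside a meager subset of $\mathcal X^N$, either the solution blows up in finite time, or it is global and $\sup_{t\geq0}\|n(t)\|_{H^s}=\infty$ for every $s>0$.
\end{thm}

\begin{rem} Some comments on the scope of these statements:
\begin{itemize}
\item For $d=2$, our solutions satisfy $u_3=E_3=B_1=B_2=0$, so they solve exactly the system of~\cite{DIP}, and (ii) also holds within that class. The uniform $H^N$ bound of~\cite{DIP} is thus false if only the $H^N$ norm of the data is assumed small.
\item With $\epsilon=\|U(0)\|_{H^N}$, the cascade of Theorem~\ref{thmcascade} takes a time $O(\epsilon^{-4})$ if $d=2$ and $O(\epsilon^{-2})$ if $d=1$, with constants depending on $K$ and $\delta$. Its data also satisfy $\|\langle x\rangle^\gamma U(0)\|_{H^N}\to0$ for every $\gamma<\frac{3-d}4$.
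\item Dimension three is critical for the construction. The amplitude tends to zero and the energy stays bounded, but the energy is not small. We make no claim about small $H^N$ data on $\R^3$.
\item We do not decide which alternative occurs in (ii), and we obtain no growth rate.
\end{itemize}
\end{rem}

The proof has two parts. We first construct a cascade for a system of transport equations which governs the envelopes of finitely many collinear wave packets. We then show by an energy estimate that $(EM)$ follows this system. The main point is to lose almost nothing at each of the many steps of the cascade. This is achieved by reversing time and proving that a long light pulse decays almost entirely when it meets an arbitrarily small seed.

\subsection{Stability and instability for related models}

The theorem of Germain and Masmoudi was extended to all sound speeds, with integrable decay, by Ionescu and Pausader~\cite{IP}, and to the two-fluid system by Guo, Ionescu and Pausader~\cite{GIP}. The two-dimensional theorem~\cite{DIP} uses both spatial weights and rotation vector fields. In dimension one, Guo, Han and Zhang~\cite{GHZ} proved global regularity for small localized solutions of the electrostatic model. For data with vorticity, Ionescu and Lie~\cite{IL} obtained a lifespan inversely proportional to its size.

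Localization is not needed in every Klein-Gordon problem. Schottdorf~\cite{Sch} proved small data scattering in unweighted Sobolev spaces, in dimension at least two, for semilinear quadratic systems with one speed and non-resonant masses. For scalar quasilinear equations on the line, Huang, Ifrim and Tataru~\cite{HIT} control unweighted data of size $\epsilon$ up to times of order $\epsilon^{-4}$.

On the side of instability, Lu and Texier~\cite{LT} gave a general criterion for the instability of large high-frequency WKB solutions, which covers models of Raman scattering. The use of a long chain of resonances to inflate Sobolev norms is due to Colliander, Keel, Staffilani, Takaoka and Tao~\cite{CKSTT}, for the cubic Schr\"odinger equation on $\T^2$. Hani~\cite{Hani} combined such instability with a Baire argument, and unbounded orbits on product spaces were found in~\cite{HPTV}. Quasilinear examples were recently obtained for periodic water waves with constant vorticity~\cite{LMMT}, for Schr\"odinger equations~\cite{CGIS}, and on Schwarzschild-AdS spacetimes~\cite{KM}. In these cascade results, the geometry confines the waves in at least one direction. Here they are free to disperse. To our knowledge, no instability of the constant state was known for the irrotational one-fluid system on $\R^d$.

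Several ingredients are borrowed. Raman cascades, photon acceleration and pump depletion in Raman amplifiers are known in plasma physics~\cite{CKW,Wilks,MSF}. The Lax pair of the three-wave system, and the factorization of its scattering matrix behind~\eqref{keyidentity}, go back to Zakharov and Manakov~\cite{ZM} and Kaup~\cite{Kaup}; see also~\cite{KRB,BJM}. The trace formula in Lemma~\ref{lemNFT}~(i) is classical~\cite{FT}. Treating the phases as independent variables is the method of Joly, M\'etivier and Rauch~\cite{JMR}. Apart from the standard theory of symmetric hyperbolic systems~\cite{Kato,Majda}, everything we use is proved below.

\section{Notations}

\begin{itemize}
\item $A\lesssim B$ stands for $A\leq CB$, with $C$ independent of the small parameters $h$ and $\mu$.
\item $\langle x\rangle=\sqrt{1+|x|^2}$ and $\|f\|_{H^s}=\|\langle D\rangle^sf\|_2$. The norm $W^{N,\infty}$ controls derivatives up to order $N$ in $L^\infty$.
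\item $P_{<K}$ and $P_{\geq K}$ are the sharp Fourier projections on $\{|\xi|<K\}$ and $\{|\xi|\geq K\}$.
\item $x=(x_1,x')$. The slow variables are $\tau\in\R$, $X\in\R$ and $Y\in\R^{d-1}$. If $d=1$, then $x'$ and $Y$ are absent.
\item The Hermitian product $\langle\cdot,\cdot\rangle$ is antilinear in its second argument, and c.c.\ is the complex conjugate of the preceding expression.
\end{itemize}

\section{A symmetric hyperbolic formulation}\label{secsym}

\subsection{The system}

Let $\sigma=\int_1^\rho r^{-1}\sqrt{p'(r)}\,dr$. As functions of $\sigma$, we have $n=\sigma/c+O(\sigma^2)$ and $\sqrt{p'(\rho)}=c+c_1\sigma+O(\sigma^2)$ for a constant $c_1$. The fluid equations become
$$
\partial_t\sigma+u\cdot\nabla\sigma+\sqrt{p'(\rho)}\,\nabla\cdot u=0,\qquad
\partial_tu+u\cdot\nabla u+\sqrt{p'(\rho)}\,\nabla\sigma+E=-u\times B .
$$
Thus $V=(\sigma,u,E,B)$ solves
\begin{equation}\label{sym}
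\partial_tV+\sum_{j=1}^dA_j(V)\partial_jV+A_0V=\mathcal N(V),
\end{equation}
where the matrices $A_j(V)$ are smooth and symmetric, $A_0V=(0,E,-u,0)$ is antisymmetric, and $\mathcal N(V)=(0,-u\times B,nu,0)$.

\subsection{Plane waves}

On $e^{i(\xi x_1-\omega t)}$, the linearized operator acts as the skew-Hermitian matrix
$$
\cL(\omega,\xi)=-i\omega+i\xi A_1(0)+A_0 .
$$
Its range is the orthogonal complement of its kernel. It is block diagonal:
\begin{itemize}
\item The longitudinal block $(\sigma,u_1,E_1)$ is singular exactly for $\omega\in\{0,\pm\Lambda_a(\xi)\}$. For $\omega=0$, its kernel lies in $\{u_1=0\}$. For $\omega=\xi=0$, the kernel is the $\sigma$ axis.
\item The transverse block $(u_2,E_2,B_3)$ is singular exactly for $\omega\in\{0,\pm\Lambda_b(\xi)\}$. For $\omega=0$, its kernel lies in $\{E_2=0\}$.
\item The second transverse block $(u_3,E_3,B_2)$ is singular for the same values of $\omega$, and the block $B_1$ only for $\omega=0$.
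\end{itemize}
For $\omega=\Lambda_a(\xi)$, respectively $\omega=\Lambda_b(\xi)$, the kernels of the first two blocks are spanned by
\begin{equation}\label{eigen}
R^a(\xi):\ (\sigma,u_1,E_1)=\frac{(-ic\xi,-i\omega,1)}{\sqrt{2\omega}},\qquad
R^b(\xi):\ (u_2,E_2,B_3)=\frac{(1,i\omega,i\xi)}{\sqrt{2\omega}}.
\end{equation}
These vectors satisfy the linearization of~\eqref{constraints}. With $\Lambda$ the corresponding dispersion relation,
\begin{equation}\label{normalization}
|R|^2=\omega,\qquad\langle A_1(0)R,R\rangle=\omega\Lambda'(\xi).
\end{equation}

\subsection{The quadratic terms}

Suppose that $V$ depends only on $x_1$, takes values in the first two blocks, and satisfies $B_3=\partial u_2$, where $\partial=\partial_1$. Moved to the right-hand side of~\eqref{sym}, the quadratic terms form a vector $Q(V)$ whose only nonzero components are
\begin{equation}\label{quad}
\begin{aligned}
Q_\sigma&=-u_1\partial\sigma-c_1\sigma\partial u_1,&\qquad Q_{E_1}&=\sigma u_1/c,\\
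Q_{u_1}&=-u_1\partial u_1-c_1\sigma\partial\sigma-u_2\partial u_2,&Q_{E_2}&=\sigma u_2/c .
\end{aligned}
\end{equation}
In particular $Q_{u_2}=-u_1\partial u_2+u_1B_3$ vanishes.

\section{A ladder of resonances}

\subsection{Raman triads}

\begin{lem}\label{lemell}
For every $k\in\R$ there is a unique $\ell(k)>0$ such that
$$
\Lambda_b(k+\ell(k))=\Lambda_b(k)+\Lambda_a(\ell(k)).
$$
The function $\ell$ is real analytic, strictly decreasing, and larger than $1$. As $k\to-\infty$, $\ell(k)/|k|\to2/(1-c)$.
\end{lem}

\begin{proof}
After squaring and dividing by $l>0$, the equation reads
$$
H(k,l)\overset{def}{=}2\Lambda_b(k)\sqrt{c^2+l^{-2}}+l^{-1}-2k-(1-c^2)l=0 .
$$
We have $\partial_lH<0$, and $H$ goes from $+\infty$ to $-\infty$ as $l$ goes from $0$ to $\infty$. This gives existence, uniqueness and analyticity. Since $|\Lambda_b'|<1$, the root satisfies $1<\Lambda_a(l)<l$. Hence $\partial_kH=2\Lambda_b'(k)\Lambda_a(l)/l-2<0$ at the root, and $\ell'<0$. For $k<0$, the equation gives $(1-c^2)\ell\geq2|k|$, and therefore $(1-c^2)\ell=2|k|(1+c+o(1))$ as $k\to-\infty$.
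\end{proof}

Set $\sS(k)=k+\ell(k)$. Then $\sS(k)=k+O(1)$ as $k\to+\infty$, while $\sS(k)/|k|\to\frac{1+c}{1-c}$ as $k\to-\infty$.

\subsection{Choice of the frequencies}\label{secladder}

For integers $i,J\geq0$, consider the analytic function $\sS^J(k)-\sS(-\sS(-\sS^i(k)))$, where powers denote iterates. It tends to $-\infty$ as $k\to+\infty$, so its zeros are isolated. Fix, once and for all, a number $k_0>0$ which is a zero of none of these functions and satisfies $\Lambda_b'(k_0)>c$. Define
$$
l_j=\ell(k_j),\qquad k_{j+1}=k_j+l_j .
$$
Then $k_j\to\infty$, whereas $1<l_j\leq l_0$.

For $J$ large, there is $k_*<0$ with $\sS(k_*)=k_J$, and we set $l_*=\ell(k_*)$. This triad describes the backscattering of the last photon. As $J\to\infty$, we have $k_*\to-\infty$, $l_*\to\infty$ and
\begin{equation}\label{fraction}
\frac{c^2l_*^2}{2\Lambda_a(l_*)\Lambda_b(k_J)}\longrightarrow\frac c{1+c}.
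\end{equation}

From now on $J$ is fixed. Let $\mathcal J=\{0,\dots,J-1,*\}$, and write $j^+=j+1$ for $j\neq*$, and $*^+=J$. Our set of \emph{waves} consists of the plasmons $l_j$, $j\in\mathcal J$, and of the photons $k_i$, $i\in\mathcal J\cup\{J\}$. A wave $w$ has a wave number $\xi_w$, a time frequency $\omega_w=\Lambda(\xi_w)$, a velocity $v_w=\Lambda'(\xi_w)$ and a polarization $R_w$ given by~\eqref{eigen}.

The \emph{triad} $j\in\mathcal J$ consists of $l_j$, $k_j$ and $k_{j^+}$. Its velocities are ordered as follows:
\begin{equation}\label{order}
0<\Lambda_a'(l_j)<\Lambda_b'(k_j)<\Lambda_b'(k_{j+1})\quad(j\neq*),\qquad
\Lambda_b'(k_*)<0<\Lambda_a'(l_*)<\Lambda_b'(k_J).
\end{equation}
The next lemma shows that there are no other relevant resonances.

\begin{lem}\label{lemres}
Let $(\omega,\xi)=(\omega_w,\xi_w)\pm(\omega_{w'},\xi_{w'})$ for two waves $w,w'$.

(i) If both are plasmons, then $|\omega|\neq\Lambda_a(\xi)$. Moreover $\omega\neq0$, unless $w=w'$ and the sign is $-$.

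(ii) If both are photons, then $|\omega|=\Lambda_a(\xi)$ only when this is the relation of a triad $j\in\mathcal J$.

(iii) If $w$ is a photon and $w'$ a plasmon, then $|\omega|=\Lambda_b(\xi)$ only when this is the relation of a triad $j\in\mathcal J$.
\end{lem}

\begin{proof}
We use the inequalities
\begin{equation}\label{subadd}
\Lambda_a(\xi+\eta)<\Lambda_a(\xi)+\Lambda_a(\eta)\leq\Lambda_b(\xi)+\Lambda_b(\eta).
\end{equation}
They give (i), since the $l_j$ are positive and distinct.

In (ii), \eqref{subadd} excludes the sum. Suppose that $\Lambda_b(k')-\Lambda_b(k)=\Lambda_a(k'-k)$ for two photons of our set. If $k'>k$, then $k'=\sS(k)$, which is a triad relation. If $k'<k$, then $|k'|>|k|$ forces $k'=k_*$ and $k=k_i$ with $0\leq i\leq J$. By reflection, $-k_*=\sS(-k_i)$. Thus $k_J=\sS(-\sS(-k_i))$, which the choice of $k_0$ excludes.

In (iii), let $k$ be the photon and $l_j$ the plasmon. A resonant sum means $l_j=\ell(k)$, so $k=k_j$ since $\ell$ is injective. A resonant difference has $\omega>0$ by~\eqref{subadd}. It means $l_j=\ell(k-l_j)$, so $k=k_{j^+}$.
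\end{proof}

\subsection{The envelope system}

Write $z_w$ for the envelope of the wave $w$, and more specifically $a_j$ for the plasmons and $b_i$ for the photons. We will see in Section~\ref{secenergy} that the envelopes should solve
\begin{equation}\label{ladder}
\left\{
\begin{aligned}
(\partial_\tau+\Lambda_a'(l_j)\partial_X)a_j&=\Gamma_j\,b_{j^+}\overline{b_j}\\
(\partial_\tau+\Lambda_b'(k_i)\partial_X)b_i&=\Gamma_i\,b_{i^+}\overline{a_i}-\sum_{j\,:\,j^+=i}\Gamma_j\,a_jb_j ,
\end{aligned}
\right.
\qquad
\Gamma_j=\frac{l_j}{\sqrt{8\Lambda_a(l_j)\Lambda_b(k_j)\Lambda_b(k_{j^+})}},
\end{equation}
where the term $\Gamma_ib_{i^+}\overline{a_i}$ is absent for $i=J$. By Lemma~\ref{lemwp}, this system is globally well posed in $L^2$ and conserves the photon number and the energy,
$$
\sum_i\|b_i\|_2^2\qquad\mbox{and}\qquad\mathcal E=\sum_w\omega_w\|z_w\|_2^2 .
$$
It is also invariant under the time reversal $z(\tau,X)\mapsto-z(-\tau,-X)$.

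\section{The two main propositions and plan of the proof}

The first proposition is the cascade for the envelope system.

\begin{prop}\label{propcascade}
For every $\delta>0$, there are $T>0$ and a smooth solution of~\eqref{ladder}, compactly supported on $[0,T]\times\R$, such that
\begin{itemize}
\item[(a)] $a_*(0)=0$ and $\sum_{i\neq0}\|b_i(0)\|_2^2\leq\delta$,
\item[(b)] $\|a_*(T)\|_2^2\geq1-\delta$ and $\|b_*(T)\|_2^2\geq1-\delta$,
\item[(c)] $|\mathcal E-\Lambda_b(k_J)|\leq\delta$.
\end{itemize}
\end{prop}

Recall that $\Lambda_b(k_J)=\Lambda_a(l_*)+\Lambda_b(k_*)$. Nearly all the energy therefore starts at wave numbers at most $\max(k_0,l_0)$, and ends at $l_*$ and $k_*$.

The second proposition transfers solutions of~\eqref{ladder} to $(EM)$. The envelopes may depend on $Y$, which enters~\eqref{ladder} as a parameter. For $0<h\leq\mu$, set
$$
U^{app}(t,x)=h\sum_wz_w(ht,hx_1,\mu x')R_we^{i(\xi_wx_1-\omega_wt)}+\mbox{c.c.},\qquad
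\varrho=h^{\frac12}\mu^{\frac{1-d}2}.
$$
The number $\varrho$ is the size of $U^{app}$ in $L^2$.

\begin{prop}\label{propapprox}
Let $z$ be a smooth solution of~\eqref{ladder}, compactly supported on $[0,T]\times\R^d$, and let $N\in\mathbb N$. If $h\leq\mu$ and $\mu^2/h$ is small enough, then $(EM)$ has a smooth irrotational solution on $[0,T/h]$, supported in $\{|x|\lesssim1/h\}$, such that for all $t\in[0,T/h]$
$$
\|U(t)-U^{app}(t)\|_{H^N}\lesssim\frac{\mu^2}h\,\varrho,\qquad\|U(t)\|_{W^{N,\infty}}\lesssim h .
$$
\end{prop}

The rest of the paper is organized as follows.
\begin{itemize}
\item Section~\ref{sectriad} proves the depletion theorem for a single triad.
\item Section~\ref{secchain} iterates it and proves Proposition~\ref{propcascade}.
\item Section~\ref{secenergy} proves Proposition~\ref{propapprox}.
\item Section~\ref{secproofs} deduces the two theorems.
\item The appendix contains the Cauchy theory of~\eqref{ladder} and the facts we need on the nonlinear Fourier transform.
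\end{itemize}

\section{Depletion within one triad}\label{sectriad}

By~\eqref{order}, the wave of highest time frequency in a triad is also the fastest. Call its envelope $f$. Call $g$ the envelope with the lowest velocity, and $m$ the remaining one. In the frame moving with $m$, an isolated triad solves
\begin{equation}\label{triad}
(\partial_\tau-\beta\partial_X)g=\Gamma f\overline m,\qquad
\partial_\tau m=\Gamma f\overline g,\qquad
(\partial_\tau+\alpha\partial_X)f=-\Gamma gm,
\end{equation}
with $\alpha,\beta,\Gamma>0$. We set $\gamma=\alpha+\beta$, and use capital letters for the rescaled envelopes
$$
G=\frac{\Gamma g}{\sqrt{\beta\gamma}},\qquad M=\frac{\Gamma m}{\sqrt{\alpha\beta}},\qquad F=\frac{\Gamma f}{\sqrt{\alpha\gamma}} .
$$

We study the collision of a pulse $f_0$ with a seed $g_0$. The data are bounded, and for some $X_1<X_2<X_3$,
\begin{equation}\label{collision}
\operatorname{Supp}f_0\subset[X_1,X_2],\qquad\operatorname{Supp}g_0\subset[X_2,X_3],\qquad m_0=0 .
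\end{equation}
For $\lambda\in\R$, let $\vartheta(\lambda)$ be the modulus of the $(1,2)$ entry of the transfer matrix of
$$
\psi'=\begin{pmatrix}i\alpha\lambda&\overline{G_0}\\-G_0&0\end{pmatrix}\psi
$$
across $[X_2,X_3]$. This transfer matrix is unitary, so $0\leq\vartheta\leq1$. The function $\vartheta$ is continuous and does not change if the seed is translated. For a real seed, $\vartheta(0)=|\sin\int G_0|$.

\subsection{The outcome of a collision}

In the next statement, $\fb_q$ is the scattering coefficient of the potential $q$, defined in Section~\ref{secNFT}.

\begin{lem}\label{lemcollision}
Assume~\eqref{collision} and let $I=[X_1,X_3]$. For $\tau\geq0$, $m(\tau)$ is supported in $I$ and $f(\tau)$ in $[X_1,\infty)$. There are a bounded function $m_\infty$ supported in $I$ and times $\tau_k\to\infty$ such that
$$
(g,m,f)(\tau_k)\to(0,m_\infty,0)\quad\mbox{in }L^2_{loc}(\R).
$$
Furthermore, for all $\lambda\in\R$,
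\begin{equation}\label{keyidentity}
|\fb_{M_\infty}(\gamma\lambda)|=\vartheta(\lambda)\,|\fb_{F_0}(\beta\lambda)| .
\end{equation}
\end{lem}

\begin{proof}
In the first two steps we assume that the data are smooth. The conclusions of these steps extend to bounded data by approximation in $L^2$, thanks to Lemma~\ref{lemwp} and to the continuity of transfer matrices with respect to the $L^1$ norm of the potential.

\medskip\noindent\underline{Supports and fluxes.} The system implies
$$
\partial_\tau(|m|^2+|f|^2)+\alpha\partial_X|f|^2=0,\qquad
\partial_\tau(|g|^2-|m|^2)-\beta\partial_X|g|^2=0 .
$$
Integrating the first law over $(-\infty,X_1)$ shows that $m=f=0$ there. The pair $(g,m)$ solves a linear system with bounded coefficients and nonpositive velocities, so it vanishes on $(X_3,\infty)$. The first law also gives $\|m(\tau)\|_2\leq\|f_0\|_2$. Integrating the two laws over $(-\infty,X)$ and $(X,\infty)$ respectively, we find for almost every $X$
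\begin{equation}\label{flux}
\alpha\int_0^\infty|f(\tau,X)|^2d\tau\leq\|f_0\|_2^2,\qquad
\beta\int_0^\infty|g(\tau,X)|^2d\tau\leq\|f_0\|_2^2+\|g_0\|_2^2 .
\end{equation}

\medskip\noindent\underline{A conserved matrix entry.} In rescaled form, \eqref{triad} reads
$$
(\partial_\tau-\beta\partial_X)G=\alpha F\overline M,\qquad\partial_\tau M=\gamma F\overline G,\qquad(\partial_\tau+\alpha\partial_X)F=-\beta GM .
$$
A direct computation shows that this is the equation $\partial_\tau\mathcal U-\partial_X\mathcal V+[\mathcal U,\mathcal V]=0$ for
$$
\mathcal U=\begin{pmatrix}i\alpha\lambda&\overline G&M\\-G&0&F\\\overline M&\overline F&-i\beta\lambda\end{pmatrix},\qquad
\mathcal V=\begin{pmatrix}0&\beta\overline G&0\\-\beta G&-i\alpha\beta\lambda&-\alpha F\\0&-\alpha\overline F&0\end{pmatrix}.
$$
Let $\Phi^{I'}(\tau)$ be the transfer matrix of $\partial_X\Psi=\mathcal U\Psi$ across an interval $I'$, from left to right. On a given bounded time interval, choose $I'\supset I$ containing the support of the solution. At both ends of $I'$, $\mathcal V$ equals $\mathcal V_0=\operatorname{diag}(0,-i\alpha\beta\lambda,0)$. Hence $\partial_\tau\Phi^{I'}=[\mathcal V_0,\Phi^{I'}]$, and the entry $\Phi^{I'}_{13}$ is constant.

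To the right of $I$, the first row of $\mathcal U$ is $(i\alpha\lambda,0,0)$. To the left of $I$, its third column is $(0,0,-i\beta\lambda)^T$. It follows that $|\Phi^I_{13}|=|\Phi^{I'}_{13}|$, so $|\Phi^I_{13}|$ is independent of $\tau\geq0$.

At $\tau=0$, we have $\Phi^I=\Phi^{[X_2,X_3]}\Phi^{[X_1,X_2]}$. The first factor mixes only the indices $1,2$, and the second only the indices $2,3$. Thus $\Phi^I_{13}=\Phi^{[X_2,X_3]}_{12}\Phi^{[X_1,X_2]}_{23}$. After multiplication of $\Psi$ by $e^{i\beta\lambda X}$, the $(2,3)$ block is~\eqref{ZS} with potential $F_0$ and spectral parameter $\beta\lambda$. We conclude that
\begin{equation}\label{entry}
|\Phi^I_{13}(\tau)|=\vartheta(\lambda)|\fb_{F_0}(\beta\lambda)|\qquad\mbox{for all }\tau\geq0 .
\end{equation}

\medskip\noindent\underline{The limit $\tau\to\infty$.} By~\eqref{flux} and the Cauchy-Schwarz inequality, $m(\tau)=\Gamma\int_0^\tau f\overline g$ is uniformly bounded and converges almost everywhere. It thus converges in $L^2$ to a bounded function $m_\infty$. Also by~\eqref{flux}, $e^{-|X|}(|f|^2+|g|^2)$ is integrable on $(0,\infty)\times\R$, which provides the times $\tau_k$.

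Along these times, $\Phi^I$ converges to the transfer matrix for $(G,M,F)=(0,M_\infty,0)$. Up to a scalar phase, the $(1,3)$ block is then~\eqref{ZS} with potential $M_\infty$ and spectral parameter $\gamma\lambda$. Hence~\eqref{entry} gives~\eqref{keyidentity}.
\end{proof}

\subsection{Long pulses are completely depleted}

\begin{df}\label{defslow}
Let $(q_r)_{r\geq1}$ be a bounded sequence in $L^2(\R)$, each term of which is bounded and compactly supported. We call it slowly varying if, for every $\eta>0$, $\int_{|\xi|>\eta}|\widehat{q_r}|^2\to0$ as $r\to\infty$.
\end{df}

\begin{prop}\label{propdeplete}
Fix a real seed $g_0\in C_c^\infty(\R)$ with $0<\int G_0<\pi$. Let $(f_r)$ be slowly varying, with $\|f_r\|_2\to1$. For each $r$, place any translate of $g_0$ to the right of $\operatorname{Supp}f_r$, and let $m_r$ be the function $m_\infty$ given by Lemma~\ref{lemcollision}. Then $(m_r)$ is slowly varying and $\|m_r\|_2\to1$.
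\end{prop}

\begin{proof}
Let $e_q=\frac1{2\pi}\log(1+|\fb_q|^2)$, and set $e_r^{in}(\lambda)=e_{F_r}(\beta\lambda)$ and $e_r^{out}(\lambda)=e_{M_r}(\gamma\lambda)$. By Lemma~\ref{lemNFT}~(i),
\begin{equation}\label{masses}
\int e_r^{in}=\frac{\Gamma^2}{\alpha\beta\gamma}\|f_r\|_2^2,\qquad\int e_r^{out}=\frac{\Gamma^2}{\alpha\beta\gamma}\|m_r\|_2^2 .
\end{equation}
Since $\vartheta^2(1+y)\leq1+\vartheta^2y\leq1+y$ for $y\geq0$, the identity~\eqref{keyidentity} gives
$$
0\leq e_r^{in}-e_r^{out}\leq\min\Big(e_r^{in},\ \frac1\pi\log\frac1\vartheta\Big).
$$
As $\vartheta(0)>0$, the function $\log(1/\vartheta)$ is bounded near the origin. By Lemma~\ref{lemNFT}~(ii), $\int_{|\lambda|>\eta}e_r^{in}\to0$ for every $\eta>0$. Therefore $\limsup_r\int(e_r^{in}-e_r^{out})\leq C\eta$ for all small $\eta$, and~\eqref{masses} shows that $\|m_r\|_2\to1$.

Finally, $e_r^{out}\leq e_r^{in}$ implies $\int_{|\lambda|>\eta}e_r^{out}\to0$ for every $\eta>0$. By Lemma~\ref{lemNFT}~(ii) again, $(m_r)$ is slowly varying.
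\end{proof}

The same envelope is rescaled differently in two consecutive triads, so its scattering data cannot be passed from one triad to the next. Definition~\ref{defslow} involves only the linear Fourier transform, and this is what makes the iteration possible.

\section{The cascade for the envelope system}\label{secchain}

\subsection{Descending the ladder}

\begin{lem}\label{lemdescent}
Let $0\leq j\leq J$ and $\delta>0$. Let $(f_r)$ be slowly varying, with $\|f_r\|_2\to1$ and $\operatorname{Supp}f_r\subset(-\infty,X_r]$. For every large $r$, there are $T\geq0$ and seeds $g^0,\dots,g^{j-1}\in C_c^\infty((X_r,\infty))$, each of $L^2$ norm at most $\delta$, with the following property. The solution of~\eqref{ladder} with data $b_j=f_r$, $a_i=g^i$ for $0\leq i<j$, and all other components zero, satisfies
$$
\|b_0(T)\|_2^2>1-\delta .
$$
\end{lem}

\begin{proof}
We argue by induction on $j$. For $j=0$, take $T=0$.

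Let $j\geq1$, and work in the frame moving at the velocity $\Lambda_b'(k_{j-1})>c$. In this frame, all plasmons move to the left. The triad $j-1$ is~\eqref{triad} with $(g,m,f)=(a_{j-1},b_{j-1},b_j)$. Fix a nonnegative, nonzero $g_0\in C_c^\infty((0,1))$, so small that $\|g_0\|_2\leq\delta$ and $\int G_0<\pi$, and take $g^{j-1}=g_0(\cdot-X_r)$. Proposition~\ref{propdeplete} gives a slowly varying sequence $(m_r)$, with $\|m_r\|_2\to1$ and $\operatorname{Supp}m_r\subset(-\infty,X_r+1]$.

Apply the induction hypothesis to $(m_r)$ and the points $X_r+1$, and fix a large $r$. We obtain seeds $\tilde g^0,\dots,\tilde g^{j-2}$ supported in $(X_r+1,\infty)$, a solution $\tilde z$, and a time $\tilde T$ such that $\|\tilde b_0(\tilde T)\|_2^2>1-\delta$.

Let $\tau_k$ be the times of Lemma~\ref{lemcollision} for the collision of $f_r$ with $g^{j-1}$. For $i\leq j-2$, let $g^i$ be the translate of $\tilde g^i$ which free transport brings to $\tilde g^i$ at time $\tau_k$. During $[0,\tau_k]$, these freely transported seeds stay in $(X_r+1,\infty)$, where $b_{j-1}$ vanishes. They are coupled only to $b_0,\dots,b_{j-1}$. Hence the triad solution, together with these free seeds and zero in the remaining components, is an exact solution $z^k$ of~\eqref{ladder} on $[0,\tau_k]$.

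By Lemma~\ref{lemcollision}, $z^k(\tau_k)\to\tilde z(0)$ in $L^2_{loc}$. Finite speed of propagation and continuity of the flow in $L^2$ imply that $z^k(\tau_k+\tilde T)\to\tilde z(\tilde T)$ in $L^2_{loc}$. The conclusion follows with $T=\tau_k+\tilde T$ and $k$ large.
\end{proof}

\subsection{Proof of Proposition~\ref{propcascade}}

We prescribe the solution at an intermediate time, called $\tau=0$ for now. It consists of a long pulse at the top of the ladder, with small seeds on both sides.

Let $\delta_1>0$ be small. Pick $f\in C_c^\infty((-1,1))$ with $\|f\|_2=1$, and let $f_r=r^{-1/2}f(\cdot/r)$, which is slowly varying. For $r$ large, take the following data.
\begin{itemize}
\item $b_J=f_r$.
\item $a_i(X)=-g^i(-X)$ for $0\leq i<J$, where the $g^i$ are given by Lemma~\ref{lemdescent} for $j=J$, the sequence $-f_r(-\cdot)$, the points $X_r=r$ and the parameter $\delta_1$. These seeds lie in $(-\infty,-r)$. We call $T_1$ the time given by that lemma.
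\item $b_*$ is a translate, supported in $(r,r+1)$, of a fixed seed of norm at most $\delta_1$ to which Proposition~\ref{propdeplete} applies for the triad $*$. In that triad, $(g,m,f)=(b_*,a_*,b_J)$.
\item All other components are zero.
\end{itemize}

\medskip\noindent\underline{Negative times.} Without the seed $b_*$, the solution for $\tau\leq0$ is the time reversal of the one in Lemma~\ref{lemdescent}. Its components $a_*$ and $b_*$ vanish, and the others have positive velocities, so it is supported in $\{X\leq r\}$. The seed $b_*$ has a negative velocity, so for $\tau\leq0$ it is transported freely inside $\{X>r\}$ and interacts with nothing. Thus $a_*(-T_1)=0$ and $\|b_0(-T_1)\|_2^2>1-\delta_1$. The photon number is at most $1+\delta_1^2$, so
$$
\sum_{i\neq0}\|b_i(-T_1)\|_2^2\leq\delta_1+\delta_1^2 .
$$

\medskip\noindent\underline{Positive times.} Consider the solution of the isolated triad $*$. By Lemma~\ref{lemcollision}, $b_J(\tau)$ is supported in $\{X\geq-r+\Lambda_a'(l_*)\tau\}$. The seeds $a_0,\dots,a_{J-1}$ never enter this set, since $l_i<l_*$. They are therefore transported freely, and $b_0,\dots,b_{J-1}$ remain zero. If $r$ is large, Proposition~\ref{propdeplete} gives $T_2>0$ such that $\|a_*(T_2)\|_2^2>1-\delta_1$. Since $\|b_*\|_2^2-\|a_*\|_2^2$ is conserved and nonnegative, $\|b_*(T_2)\|_2^2>1-\delta_1$ as well.

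\medskip
Evaluating the energy at $\tau=0$ gives $\mathcal E=\Lambda_b(k_J)+O(\delta_1^2)$, with a constant depending only on $J$ and $c$. It remains to take $\delta_1$ small and to shift time by $T_1$.\qed

\section{Energy estimates: from the envelopes to Euler-Maxwell}\label{secenergy}

This section proves Proposition~\ref{propapprox}. Note that $h\leq\mu\leq\mu^2/h$.

\subsection{The phases as independent variables}

Let $\theta=(\theta_b,\theta_0,\dots,\theta_{J-1},\theta_*)\in\T^{J+2}$ and $\kappa=(k_0,l_0,\dots,l_{J-1},l_*)$. To each wave we attach an angle $\Theta_w(\theta)$:
\begin{itemize}
\item the plasmon $j\in\mathcal J$ has the angle $\theta_j$,
\item the photon $i\in\{0,\dots,J\}$ has the angle $\theta_b+\theta_0+\dots+\theta_{i-1}$,
\item the photon $*$ has the angle $\theta_b+\theta_0+\dots+\theta_{J-1}-\theta_*$.
\end{itemize}
Set $\varphi_w=\Theta_w(\theta)-\omega_w\tau/h$. Then $\kappa\cdot\partial_\theta\varphi_w=\xi_w$. In each triad $j$, the phase of the photon $j^+$ is exactly the sum of the other two.

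We look for a solution of~\eqref{sym} of the form
\begin{equation}\label{lift}
V(t,x)=h\bV(ht,hx_1,\mu x',\kappa x_1).
\end{equation}
Let $D_1=\kappa\cdot\partial_\theta+h\partial_X$, $D_j=\mu\partial_{Y_j}$ for $2\leq j\leq d$, and $D_j=0$ for $j>d$. It suffices that $\bV(\tau,X,Y,\theta)$ solve
\begin{equation}\label{lifted}
\partial_\tau\bV+\frac1h\Big(\sum_jA_j(0)D_j+A_0\Big)\bV+\sum_jA_j^h(\bV)D_j\bV=\mathcal N^h(\bV),
\end{equation}
where $A_j^h(\bV)=h^{-1}(A_j(h\bV)-A_j(0))$ and $\mathcal N^h(\bV)=h^{-2}\mathcal N(h\bV)$. These functions and all their derivatives are bounded on bounded sets, uniformly in $h$. We fix a large integer $m$ and work in $\mathbf H^m=H^m(\R^d\times\T^{J+2})$.

\subsection{The approximate solution}

Let $\bV_0=\sum_wz_wR_we^{i\varphi_w}+\mbox{c.c.}$, and let $\cL$ be the operator which multiplies the coefficient of each exponential by the matrix $\cL(\omega,\xi)$ corresponding to its frequencies. Then $\cL\bV_0=0$. We construct real correctors $\bV_1,\bV_2$ such that
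\begin{equation}\label{correctors}
\cL\bV_1=Q(\bV_0)-\Big(\sum_w(\partial_\tau+A_1(0)\partial_X)(z_wR_w)\,e^{i\varphi_w}+\mbox{c.c.}\Big),\qquad
\cL\bV_2=-\sum_{j\geq2}A_j(0)\partial_{Y_j}\bV_0 .
\end{equation}
Here $Q$ is given by~\eqref{quad} with $\partial=\kappa\cdot\partial_\theta$. The correctors will be finite sums of exponentials, with coefficients which are smooth, compactly supported and independent of $h,\mu$. We only need to check that each term on the right-hand sides lies in the range of the relevant matrix $\cL(\omega,\xi)$.

\medskip\noindent\underline{Transverse derivatives.} For $j=2,3$, the vector $A_j(0)R^a$ lies in the transverse blocks. The vector $A_2(0)R^b$ lies in the longitudinal block, and $A_3(0)R^b$ in the block $B_1$. In each case $\cL(\omega_w,\xi_w)$ is invertible on the block concerned, because $\omega_w\neq0$ and $\Lambda_a(\xi_w)\neq\Lambda_b(\xi_w)$. This gives $\bV_2$.

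\medskip\noindent\underline{Products which do not come from a triad relation.} We use~\eqref{quad}, Lemma~\ref{lemres}, and the description of the kernels in Section~\ref{secsym}.
\begin{itemize}
\item The product of two plasmons is longitudinal. This block is invertible, except for the product of a plasmon with its own conjugate. In that case $\omega=\xi=0$, and we need the $\sigma$ component to vanish. It does, because for a single plasmon $u_1$ is a real multiple of $\sigma$, so that $Q_\sigma$ is a multiple of $\partial(\sigma^2)$.
\item The product of two photons has only a $u_1$ component. The longitudinal block is invertible unless $\omega=0$, and then its kernel lies in $\{u_1=0\}$.
\item The product of a photon and a plasmon has only an $E_2$ component. The transverse block is invertible unless $\omega=0$, and then its kernel lies in $\{E_2=0\}$.
\end{itemize}

\medskip\noindent\underline{The remaining terms.} They carry a phase $\pm\varphi_w$, and by conjugation we may consider $\varphi_w$ only. They lie in the block of $R_w$, where the kernel is spanned by $R_w$. Let $Q_w$ be the total coefficient of $e^{i\varphi_w}$ produced by the triad relations. By~\eqref{normalization}, the solvability condition is
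$$
(\partial_\tau+v_w\partial_X)z_w=\omega_w^{-1}\langle Q_w,R_w\rangle .
$$
Consider the triad $j$, and abbreviate $l=l_j$, $\nu=\Lambda_a(l_j)$, $\omega=\Lambda_b(k_j)$, $\omega'=\Lambda_b(k_{j^+})$. By~\eqref{eigen} and~\eqref{quad}, its contributions are the following.
$$
\begin{array}{c|c|c|c}
\mbox{wave}&\mbox{component}&\mbox{value in }Q_w&\mbox{value in }\omega_w^{-1}\overline{R_w}\\\hline
b_{j^+}&E_2&-il\,a_jb_j/(2\sqrt{\nu\omega})&-i/\sqrt{2\omega'}\\[2pt]
b_j&E_2&il\,\overline{a_j}b_{j^+}/(2\sqrt{\nu\omega'})&-i/\sqrt{2\omega}\\[2pt]
a_j&u_1&-il\,b_{j^+}\overline{b_j}/(2\sqrt{\omega\omega'})&i/\sqrt{2\nu}
\end{array}
$$
The products of the last two columns are $-\Gamma_ja_jb_j$, $\Gamma_jb_{j^+}\overline{a_j}$ and $\Gamma_jb_{j^+}\overline{b_j}$. The solvability conditions are therefore exactly~\eqref{ladder}, and $\bV_1$ exists.

\medskip
Insert $\bV^{app}=\bV_0+h\bV_1+\mu\bV_2$ in~\eqref{lifted}. The terms of order $1/h$ cancel since $\cL\bV_0=0$. Those of order $\mu/h$ and $1$ cancel by~\eqref{correctors}. Every other term has a factor $h$, $\mu$ or $\mu^2/h$. The residual $\mathbf r$ thus satisfies
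\begin{equation}\label{residual}
\sup_{[0,T]}\|\mathbf r\|_{\mathbf H^m}\lesssim\mu^2/h,
\end{equation}
and $\bV^{app}$ is uniformly bounded in $\mathbf H^{m+1}$.

\subsection{The exact solution}

Let $\mathbf u$ and $\mathbf E$ be the $u$ and $E$ components of $\bV_0(0)$. Define
$$
\mathbf B=D\times\mathbf u,\qquad\mathbf n=-D\cdot\mathbf E,\qquad
\bV(0)=\big(h^{-1}\sigma|_{\rho=1+h\mathbf n},\ \mathbf u,\ \mathbf E,\ \mathbf B\big).
$$
Through~\eqref{lift}, this gives smooth data for $(EM)$ which satisfy~\eqref{constraints} exactly and are supported in $\{|x|\lesssim1/h\}$. Since the vectors $R_w$ satisfy the linearized constraints, $\|\bV(0)-\bV^{app}(0)\|_{\mathbf H^m}\lesssim\mu$.

The system~\eqref{lifted} is symmetric hyperbolic. It has a smooth local solution, which can be continued as long as $\|\bV-\bV^{app}\|_{\mathbf H^m}\leq1$. The difference $\bW=\bV-\bV^{app}$ solves
\begin{multline*}
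\partial_\tau\bW+\frac1h\Big(\sum_jA_j(0)D_j+A_0\Big)\bW+\sum_jA_j^h(\bV)D_j\bW\\
=\sum_j\big(A_j^h(\bV^{app})-A_j^h(\bV)\big)D_j\bV^{app}+\mathcal N^h(\bV)-\mathcal N^h(\bV^{app})-\mathbf r .
\end{multline*}
The operator multiplying $1/h$ has constant coefficients and is skew-adjoint, so it does not contribute to the $\mathbf H^m$ energy. The $A_j^h$ are symmetric, and the $D_j$ are constant vector fields with bounded coefficients. The usual commutator and product estimates and~\eqref{residual} give, as long as $\|\bW\|_{\mathbf H^m}\leq1$,
$$
\frac d{d\tau}\|\bW\|_{\mathbf H^m}^2\lesssim\|\bW\|_{\mathbf H^m}^2+(\mu^2/h)^2 .
$$
If $\mu^2/h$ is small, Gronwall's lemma shows that $\bV$ exists on $[0,T]$ and that $\|\bV-\bV_0\|_{\mathbf H^m}\lesssim\mu^2/h$.

Since $cn=\sigma+O(\sigma^2)$, the unknown $U$ also has the form~\eqref{lift}, with a profile equal to $\bV+O(h)$ in $\mathbf H^m$. For any profile $\mathbf F$, Sobolev embedding in $\theta$ and a change of variables in $(X,Y)$ give
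$$
\|h\mathbf F(hx_1,\mu x',\kappa x_1)\|_{H^N(\R^d)}\lesssim\varrho\|\mathbf F\|_{\mathbf H^m},
$$
provided $m$ is large. Sobolev embedding in all variables bounds the $W^{N,\infty}$ norm of the same function by $Ch\|\mathbf F\|_{\mathbf H^m}$. As $U^{app}$ has the profile $\bV_0$, both estimates of Proposition~\ref{propapprox} follow. The statement on the support follows from finite speed of propagation.\qed

\medskip
If $d\leq2$, the data satisfy $u_3=E_3=B_1=B_2=0$. This persists by uniqueness and the reflection symmetry in $x_3$.

\section{Cascade and instability}\label{secproofs}

\subsection{Proof of Theorem~\ref{thmcascade}}

Choose $J$ so large that $\min(l_*,|k_*|)>K$ and that the left-hand side of~\eqref{fraction} exceeds $\frac c{1+c}-\frac\delta2$. Increasing $K$ slightly, we may assume that it differs from all the $|\xi_w|$. Write $\omega_J=\Lambda_b(k_J)$.

Let $z^1$ be given by Proposition~\ref{propcascade} with a small parameter $\delta_1$. If $d=1$, set $z=z^1$. If $d\geq2$, pick $\chi\in C_c^\infty(\R^{d-1};[0,1])$, equal to $1$ on a set of measure $1$ and supported in a set of measure at most $1+\delta_1$. Let $z$ solve~\eqref{ladder} with data $\chi(Y)z^1(0,X)$. By Lemma~\ref{lemwp}, $z$ is smooth and compactly supported on $[0,T]\times\R^d$, and it equals $z^1$ where $\chi=1$. Properties (a), (b), (c) thus hold for $z$, with norms in $L^2(\R^d)$ and errors at most $C_J\delta_1$.

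Apply Proposition~\ref{propapprox} with $\mu=\eta\sqrt h$, where $\eta$ is small and $h\leq\eta^2$. Then
$$
\varrho=\eta^{\frac{1-d}2}h^{\frac{3-d}4},\qquad\varrho^{-1}\|U-U^{app}\|_{H^N}\leq C(z,N)\,\eta^2 .
$$

As $h\to0$, the packets in $U^{app}$ concentrate in frequency at the points $\pm\xi_we_1$. If two different packets concentrate at the same point, their time frequencies differ. Their polarizations are then orthogonal, being eigenvectors of one skew-Hermitian matrix for different eigenvalues. Consequently, if $\mathfrak m$ is an even symbol of polynomial growth which is continuous at these points, then for fixed $\tau$
$$
\lim_{h\to0}\varrho^{-2}\|\mathfrak m(D)U^{app}(\tau/h)\|_2^2=2\sum_w\omega_w|\mathfrak m(\xi_we_1)|^2\|z_w(\tau)\|_2^2 .
$$
In the same way, the plasmon $*$ contributes $c^2l_*^2\Lambda_a(l_*)^{-1}\|a_*(\tau)\|_2^2$ to the limit of $\varrho^{-2}\|P_{\geq K}\,cn^{app}\|_2^2$, and the other contributions are nonnegative.

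Denote by $o(1)$ any quantity which can be made arbitrarily small by choosing first $\delta_1$, then $\eta$, then $h_0$. Properties (a), (b), (c) give
\begin{gather*}
\varrho^{-2}\|U(0)\|_2^2=2\omega_J+o(1),\qquad\varrho^{-2}\|U(T/h)\|_2^2=2\omega_J+o(1),\\
\varrho^{-2}\|U(0)\|_{H^N}^2\leq2\omega_J\langle\max(k_0,l_0)\rangle^{2N}+o(1),\\
\varrho^{-2}\|P_{\geq K}U(T/h)\|_2^2\geq2\omega_J-o(1),\qquad
\varrho^{-2}\|P_{\geq K}\,cn(T/h)\|_2^2\geq\frac{c^2l_*^2}{\Lambda_a(l_*)}-o(1).
\end{gather*}
Together with the $W^{N,\infty}$ bound of Proposition~\ref{propapprox}, this proves~\eqref{size}, \eqref{transfer} and~\eqref{density}. The constant is $C_N=2\langle\max(k_0,l_0)\rangle^N$, which does not depend on $K$ or $\delta$.\qed

\subsection{Proof of Theorem~\ref{thminstab}}

Since $(EM)$ is local, a sum of solutions $U$ with disjoint supports is again a solution. We also use that the $H^s$ inner product of two fixed functions tends to zero when one of them is translated to infinity.

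\medskip\noindent\underline{Proof of (i).} Apply Theorem~\ref{thmcascade} with $\delta=c/4$ and a large $K$. Take $h$ so small that $\|U(0)\|_{H^N}\leq\epsilon$ and $Ch\leq\epsilon$. Choose an integer $L$ with $\epsilon^2/2\leq L\|U(0)\|_{H^N}^2\leq\epsilon^2$, and add $L$ translates of $U$, far apart from each other. The sum satisfies the two smallness conditions. As the mutual distances tend to infinity, the square of the $H^s$ norm of its density perturbation at time $T/h$ tends to
$$
L\|n(T/h)\|_{H^s}^2\geq\frac{K^{2s}}{4c}\,L\|U(0)\|_2^2\geq\frac{K^{2s}\epsilon^2}{8c\,C_N^2}.
$$
This exceeds $M^2$ if $K$ is large.

\medskip\noindent\underline{Proof of (ii).} Since $N>d/2+1$, the problem is locally well posed in $\mathcal X^N$, the lifespan is lower semicontinuous, and the solution depends continuously on the data~\cite{Kato}. Smooth compactly supported data are dense in $\mathcal X^N$: cut off and mollify $u$ and $E$, then define $n$ and $B$ by~\eqref{constraints}.

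For $s\in(0,1]$ and $M>0$, let $\mathcal O_{s,M}$ be the set of data whose solution satisfies $\|n(t)\|_{H^s}>M$ at some time $t\geq0$ of its lifespan. This set is open. We claim that every datum $U_0$ with a global solution belongs to its closure.

Given $\epsilon>0$, let $W$ be the solution on $[0,T]$ provided by (i). Choose a smooth compactly supported datum within distance $\epsilon$ of $U_0$, whose solution $\tilde U$ exists on $[0,T]$. For $R$ large, $\tilde U+W(\cdot-Re_1)$ is a solution on $[0,T]$. Its datum lies in $\mathcal O_{s,M}$ and within distance $2\epsilon$ of $U_0$. This proves the claim.

The data with a global solution which lie outside $\mathcal O_{s,M}$ are thus contained in the boundary of an open set, which is nowhere dense. Taking the union over positive integers $M$ and $1/s$ gives a meager set, outside of which (ii) holds.\qed

\section{Appendix: analytical tools}

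\subsection{The Cauchy problem for the envelope system}

\begin{lem}\label{lemwp}
The system~\eqref{ladder} has a global continuous flow on $L^2(\R)$, which conserves the photon number and the energy. The solution at $(\tau,X)$ depends only on the data in the convex hull of the points $X-v_w\tau$. Bounded data give solutions which are bounded on bounded time intervals. Data in $C_c^\infty$ give smooth solutions, which depend smoothly on parameters.
\end{lem}

\begin{proof}
On a time interval $[0,\tau_0]$, set $Z_w(y)=\sup_\tau|z_w(\tau,y+v_w\tau)|$. Each term in the equation for $z_w$ involves the two other members $w',w''$ of a triad. Its integral along a characteristic is bounded by a constant times
$$
\mathcal I(y)=\int_0^{\tau_0}Z_{w'}\big(y+(v_w-v_{w'})\tau\big)\,Z_{w''}\big(y+(v_w-v_{w''})\tau\big)\,d\tau .
$$
The three velocities are distinct. The Cauchy-Schwarz inequality and a linear change of variables therefore give
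$$
\|\mathcal I\|_2\leq C\tau_0^{1/2}\|Z_{w'}\|_2\|Z_{w''}\|_2,\qquad
\|\mathcal I\|_\infty\leq C\tau_0^{1/2}\|Z_{w'}\|_2\|Z_{w''}\|_\infty .
$$
By the first bound, Picard iteration converges in the norm $\sum_w\|Z_w\|_2$, on a time interval depending only on the $L^2$ norm of the data. This also gives Lipschitz dependence and the domain of dependence. By the second bound, bounded data stay bounded on a time interval of the same kind. Derivatives in $X$ and in parameters solve linear transport systems with bounded coefficients, so smoothness persists too.

Finally, let $\mathcal T_j=2\Gamma_j\operatorname{Re}\int b_{j^+}\overline{a_jb_j}\,dX$. The triad $j$ contributes $\mathcal T_j$ to the time derivatives of $\|a_j\|_2^2$ and $\|b_j\|_2^2$, and $-\mathcal T_j$ to that of $\|b_{j^+}\|_2^2$. This gives both conservation laws, and the energy makes the solution global. Negative times are reached by time reversal.
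\end{proof}

\subsection{The nonlinear Fourier transform}\label{secNFT}

Let $q$ be bounded and compactly supported. For $\lambda\in\mathbb C$, let $\psi$ be the solution of
\begin{equation}\label{ZS}
\psi_1'=i\lambda\psi_1+q\psi_2,\qquad\psi_2'=\overline q\,\psi_1
\end{equation}
which equals $(0,1)$ to the left of $\operatorname{Supp}q$. To the right of $\operatorname{Supp}q$, it has the form $(\fb_q(\lambda)e^{i\lambda X},\fa_q(\lambda))$, which defines two entire functions. From
\begin{equation}\label{monotone}
(|\psi_2|^2-|\psi_1|^2)'=2\operatorname{Im}\lambda\,|\psi_1|^2
\end{equation}
we see that $|\fa_q|\geq1$ for $\operatorname{Im}\lambda\geq0$, and that $|\fa_q|^2=1+|\fb_q|^2$ on the real line. For real $\lambda$, set
$$
e_q(\lambda)=\frac1{2\pi}\log\big(1+|\fb_q(\lambda)|^2\big).
$$

\begin{lem}\label{lemNFT}
(i) $\int_\R e_q\,d\lambda=\|q\|_2^2$.

(ii) Let $(q_r)$ be a bounded sequence in $L^2$ of bounded, compactly supported functions. It is slowly varying if and only if $\int_{|\lambda|>\eta}e_{q_r}\to0$ for every $\eta>0$.
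\end{lem}

\begin{proof}
\underline{A Riccati equation.} Eliminating $\psi_1$ gives
$$
\psi_2(X)=1+\int_{-\infty}^Xq(y)\psi_2(y)\int_y^X\overline{q(x)}e^{i\lambda(x-y)}dx\,dy .
$$
By the Riemann-Lebesgue lemma, the inner integral tends to zero uniformly as $|\lambda|\to\infty$ with $\operatorname{Im}\lambda\geq0$. Hence $\fa_q\to1$ there. The function $\log|\fa_q|$ is thus bounded and harmonic in the upper half-plane, and is the Poisson integral of its boundary values.

Take $\lambda=i\varkappa$ with $\varkappa>0$, and let $\zeta=\psi_1/\psi_2$. By~\eqref{monotone}, $|\zeta|<1$. Moreover
\begin{equation}\label{riccati}
\zeta'=-\varkappa\zeta+q-\overline q\zeta^2,\qquad\log|\fa_q(i\varkappa)|=\operatorname{Re}\int\overline q\zeta .
\end{equation}
With $\tilde q=\varkappa\zeta$, Poisson's formula becomes
\begin{equation}\label{poisson}
\int\frac{\varkappa^2}{\lambda^2+\varkappa^2}\,e_q(\lambda)\,d\lambda=\operatorname{Re}\int\overline q\,\tilde q .
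\end{equation}
Let $\mathcal K_\varkappa(X)=\varkappa e^{-\varkappa X}\mathbf 1_{X>0}$. By~\eqref{riccati}, $\tilde q=\mathcal K_\varkappa*(q-\overline q\zeta^2)$, so that
\begin{equation}\label{linearized}
\|\zeta\|_\infty\leq\frac2\varkappa\big\|\mathcal K_\varkappa*|q|\big\|_\infty,\qquad
\|\tilde q-q\|_2\leq\|\mathcal K_\varkappa*q-q\|_2+\|\zeta\|_\infty^2\|q\|_2 .
\end{equation}

\medskip\noindent\underline{Proof of (i).} As $\varkappa\to\infty$, \eqref{linearized} shows that $\tilde q\to q$ in $L^2$. Monotone convergence in~\eqref{poisson} gives the result.

\medskip\noindent\underline{Proof of (ii).} By (i) and~\eqref{poisson},
$$
\mathcal D_\varkappa(q)\overset{def}{=}\int\frac{\lambda^2}{\lambda^2+\varkappa^2}\,e_q\,d\lambda=\|q\|_2^2-\operatorname{Re}\int\overline q\,\tilde q .
$$
The $e_{q_r}$ are bounded in $L^1$. The condition on them is therefore equivalent to $\mathcal D_\varkappa(q_r)\to0$ for every $\varkappa>0$.

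Suppose that $(q_r)$ is slowly varying, and fix $\varkappa$. The multiplier of $\mathcal K_\varkappa$ is bounded, continuous, and equal to $1$ at the origin, so $\mathcal K_\varkappa*q_r-q_r\to0$ in $L^2$. For every $\eta>0$, the inequalities of Bernstein and Young give
$$
\big\|\mathcal K_\varkappa*|q_r|\big\|_\infty\leq C\eta^{1/2}\|q_r\|_2+\varkappa^{1/2}\|P_{\geq\eta}q_r\|_2 .
$$
The left-hand side thus tends to zero. By~\eqref{linearized}, $\tilde q_r-q_r\to0$ in $L^2$, and so $\mathcal D_\varkappa(q_r)\to0$.

For the converse, \eqref{riccati} implies
$$
\big(\log(1-|\zeta|^2)\big)'=\frac{2\varkappa|\zeta|^2}{1-|\zeta|^2}-2\operatorname{Re}(\overline q\zeta).
$$
Since $\zeta$ vanishes at $\pm\infty$, integration gives $\operatorname{Re}\int\overline q\,\tilde q\geq\|\tilde q\|_2^2$. Expanding the square, we obtain
$$
\|q-\tilde q\|_2^2\leq\mathcal D_\varkappa(q)\leq\|q\|_2^2 .
$$
By~\eqref{riccati} again, $\tilde q'=\varkappa(q-\tilde q-\overline q\zeta^2)$, so $\|\tilde q'\|_2\leq2\varkappa\|q\|_2$. Therefore
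$$
\|P_{\geq\eta}q_r\|_2\leq\mathcal D_\varkappa(q_r)^{1/2}+\frac{2\varkappa}\eta\|q_r\|_2 .
$$
Letting $r\to\infty$ and then $\varkappa\to0$ shows that $(q_r)$ is slowly varying.
\end{proof}

\end{document}
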